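\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\RR}{\mathbb R}
\newcommand{\Sx}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\NN}{\mathcal N}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ee}{\mathfrak e}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\allowdisplaybreaks

\begin{document}
\title{Relaxation to equilibrium of the nonlinear quantum Boltzmann equation for bosons at very low temperature, without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
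We study the homogeneous Boltzmann equation for the quasiparticles of a condensed Bose gas at low temperature $T$, keeping the full nonlinearity and the exact Bogoliubov dispersion law. The data may be large and need no symmetry. We prove that relaxation takes place in two stages. On times of order $T^{-5}$ the solution reaches a Bose--Einstein distribution whose temperature depends on the direction. On times of order $T^{-9}$ this temperature follows a quasilinear fourth order parabolic equation on the sphere, for as long as that equation has a smooth solution. Suppose that this solution tends to a stationary state, which is the case for an open set of data of unrestricted size. Then the kinetic solution is global, and it converges to the Bose--Einstein distribution with the same energy and momentum at the optimal rate $t^{-3/2}$.
\end{abstract}

\noindent{\bf Keywords:} quantum Boltzmann equation, Bogoliubov dispersion law, convergence to equilibrium, low temperature limit, angular superdiffusion.

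\section{Introduction}

In a spatially homogeneous dilute Bose gas with a well formed condensate, the density $n(t,p)$ of quasiparticles obeys (see \cite{KD,IG,EPV})
\begin{gather}
\partial_tn(t,p)=\iint_{\RR^6}\big[\mathcal R(p,p_1,p_2)-\mathcal R(p_1,p,p_2)-\mathcal R(p_2,p_1,p)\big]\,dp_1dp_2,\label{E1}\\
\begin{split}
\mathcal R(p,p_1,p_2)={}&|\mathcal M|^2\,\delta(\omega(p)-\omega(p_1)-\omega(p_2))\,\delta(p-p_1-p_2)\\
&\times\big[n(p_1)n(p_2)(1+n(p))-(1+n(p_1))(1+n(p_2))n(p)\big],
\end{split}\label{E2}\\
\omega(p)=\Big[c^2|p|^2+\Big(\frac{|p|^2}{2m}\Big)^2\Big]^{1/2},\qquad c^2=\frac{gn_c}{m}.\label{E3}
\end{gather}
Here $m$ is the atomic mass, $g$ the coupling constant, $n_c$ the density of the condensate, which is taken constant, and $\mathcal M$ the transition amplitude. Energy and momentum are conserved. The equilibria are
\[
\NN(\beta\omega(p)-u\cdot p),\qquad \NN(\varphi)=\frac1{e^\varphi-1},\qquad |u|<\beta c .
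\]

The basic question is whether solutions approach these equilibria, and how fast. The rigorous results concern simplified problems. Escobedo and Tran \cite{ET} linearise the equation, replace $\omega(p)$ by $c|p|$, and prove convergence to a stationary state at the rate $t^{-1/2}$. Escobedo \cite{Es} couples that linear model to the condensate, and Craciun and Tran \cite{CT} treat discrete versions. For the nonlinear equation with $\omega=c|p|$, Alonso, Gamba and Tran \cite{AGT} construct radial solutions and estimate their tails. With the law \eqref{E3}, Nguyen and Tran \cite{NT} prove lower bounds for radial solutions, and Soffer and Tran \cite{SoT} solve the radial Cauchy problem when $2\leftrightarrow2$ collisions are added. The recent papers \cite{ST1,ST2,HST} on classical three wave equations assume either radial symmetry or a linear dispersion law. We know of no earlier theorem on global existence or on convergence to equilibrium for non radial solutions of \eqref{E1}--\eqref{E3}, even close to equilibrium.

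For non radial data the substitution $\omega=c|p|$ changes the answer. It makes all collisions collinear, so that the energy of every ray is conserved. This is why the limit states in \cite{ET} depend on an arbitrary function on the sphere. The true equation has only four collision invariants. The physical picture goes back to Maris \cite{Ma}, Benin \cite{Be}, and Gurevich and Laikhtman \cite{GL}. A fast relaxation along rays is followed by a much slower transverse one, with a rate proportional to $T^9$ and governed by a fourth order operator. Their arguments are formal and, as far as we know, linearised. We prove a nonlinear version of this picture for large data, and deduce convergence to the true equilibrium.

\subsection{The equation at low temperature.}

Fix a reference temperature $T$. Measure energies in units of $k_BT$ and momenta in units of $k_BT/c$. Then
\[
\omega(p)=|p|\sqrt{1+\eps^2|p|^2},\qquad \eps=\frac{k_BT}{2gn_c}.
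\]
We use the variables $x=\omega(p)$ and $\sigma=p/|p|\in\Sx^2$, and write $|p|=k(x)$, $\rho=k^2k'$. With $d\sigma$ the normalised measure, we set $\langle f,h\rangle=\iint fh\,\rho\,dx\,d\sigma$.

A resonant triad $p_3=p_1+p_2$, $x_3=x_1+x_2$ is determined by $(x_1,x_2)$, which fixes the shape of the triangle, and by a rotation $U\in SO(3)$, which fixes its position. We write $f_i=f(x_i,\sigma_i)$ and $\delta f=f_1+f_2-f_3$. On resonant triads we assume that $|\mathcal M|^2$ is a constant multiple of $k_1k_2k_3\,\mm(\eps x_1,\eps x_2)$, where:
\begin{itemize}
\item[(M)] $\mm$ is symmetric and smooth on $[0,\infty)^2$, $\mm(0,0)=1$, and $\nabla\mm$ grows at most polynomially. For some $\gamma\in[0,\frac12]$,
\[
\mm(\xi_1,\xi_2)\asymp\big[(1+\xi_1)(1+\xi_2)(1+\xi_1+\xi_2)\big]^{-\gamma}.
\]
\end{itemize}
This covers the usual choice $\mm=1$ and also the exact Bogoliubov amplitude (Section \ref{SM}). We have $dp_1dp_2=8\pi^2k_1k_2k_3\,dk_1dk_2dk_3\,dU$, where $dU$ is the Haar probability. Hence, in a unit of time proportional to $T^{-5}$, equation \eqref{E1} becomes
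\begin{gather}
\partial_tn=Q(n),\qquad \langle Q(n),\psi\rangle=-\int J(n)\,\delta\psi\,d\Sigma,\label{Q}\\
J(n)=n_1n_2-n_3(1+n_1+n_2),\quad d\Sigma=w\,dx_1dx_2dU,\quad w=\rho_1\rho_2\rho_3\,\mm(\eps x_1,\eps x_2).\nonumber
\end{gather}
The value $\eps=0$ gives the \emph{collinear equation} of \cite{AGT}, whose linearisation is studied in \cite{ET}.

Let $Z^\alpha$ denote a product of $|\alpha|$ infinitesimal rotations. For a small parameter $a>0$ put
\[
v(x)=e^{ax}-1,\qquad \nu_0(x)=\frac1{\rho(x)}\int_0^xw(y,x-y)\,dy,\qquad \nu(x)=\min(x,1)+\nu_0(x),
\]
\[
\|f\|_j^2=\int_0^\infty\|f(x,\cdot)\|^2_{H^j(\Sx^2)}\,v^2\rho\,dx,\qquad \|f\|_{j,\nu}=\|\sqrt\nu f\|_j .
\]
Near $p=0$ the norm $\|\cdot\|_0$ is equivalent to the norm used in \cite{ET}. It controls the $L^1(\RR^3)$ norm with any polynomial weight. Let $X$ and $X_+$ be the spaces with norms $\|f\|_3$ and $\|\sqrt{1+\nu}f\|_3$. A \emph{solution} on $[0,t_1]$ is a non negative function in $C([0,t_1];X)\cap L^2(0,t_1;X_+)$ that satisfies \eqref{Q}.

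The initial datum is $n(0)=F(x,\sigma)$. We assume that for some $a_0>0$ and every $\alpha$,
\begin{equation}\label{F}
F\ge0,\qquad |Z^\alpha F|\le C_\alpha\frac{e^{-a_0x}}x,\qquad \cI(\sigma):=\int_0^\infty F(x,\sigma)\,x^3dx>0 .
\end{equation}
There is no condition on the size of $F$, no regularity in $x$, and no pointwise lower bound. The function $\cI$ is the energy per direction. The slow evolution is described by
\begin{equation}\label{L}
\partial_\tau\big(\beta^{-4}\big)=\kappa\operatorname{div}\operatorname{div}\big(\beta^{-14}(\nabla^2\beta)^\circ\big)\quad\text{on }\Sx^2,\qquad \beta(0)=\beta_0:=\Big(\frac{\pi^4}{15\,\cI}\Big)^{1/4},
\end{equation}
where $(\nabla^2\beta)^\circ$ is the trace free part of the Hessian and
\[
\kappa=\frac{135}{128\,\pi^4}\int_0^\infty\!\!\int_0^\infty\prod_{i=1}^3\frac{x_i^4}{\sinh(x_i/2)}\,dx_1dx_2 .
\]

\begin{proposition}\label{PL}
Problem \eqref{L} has a unique maximal smooth positive solution, defined on an interval $[0,\tau_{\max})$. It conserves $\int\beta^{-4}d\sigma$ and $\int\sigma\beta^{-4}d\sigma$. The positive stationary solutions are $\beta_*-u_*\cdot\sigma$ with $|u_*|<\beta_*$. If $\beta_0$ lies in a suitable $C^4$-open set containing all of them, then $\tau_{\max}=\infty$ and $\beta(\tau)$ converges in $C^3$ to one of them.
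\end{proposition}

\begin{theorem}\label{T1}
Assume {\rm(M)} and \eqref{F}, let $\tau_*<\tau_{\max}$, and let $a>0$ be small enough.

(i) The collinear equation has a global solution $n^0$ with datum $F$, and $\|n^0(t)-\NN(x\beta_0)\|_3\to0$ as $t\to\infty$.

(ii) For all small $\eps>0$, equation \eqref{Q} has a unique solution $n^\eps$ on $[0,\tau_*\eps^{-4}]$ with datum $F$, and
\begin{equation}\label{conv}
\lim_{\eps\to0}\ \sup_{0\le t\le\tau_*\eps^{-4}}\big\|n^\eps(t)-\NN\big(x\beta(\eps^4t)\big)-\big[n^0(t)-\NN(x\beta_0)\big]\big\|_3=0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
Assume {\rm(M)} and \eqref{F}. Suppose that $\tau_{\max}=\infty$ and that $\beta(\tau)$ converges in $C^3$ to a positive stationary solution. Let $a>0$ be small enough. Then there are $\eps_0,C>0$ such that for $0<\eps\le\eps_0$ the solution $n^\eps$ is global and $\|n^\eps(t)\|_3\le C$. There is an equilibrium $n^\eps_\infty=\NN(\beta_\eps\omega-u_\eps\cdot p)$ with the same energy and momentum as $n^\eps$, and
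\begin{equation}\label{rate}
\|n^\eps(t)-n^\eps_\infty\|_0\le\frac C{(1+\eps^4t)^{3/2}},\qquad t\ge0 .
\end{equation}
If $F$ is bounded, then also $\|n^\eps(t)-n_\infty^\eps\|_0\ge C^{-1}(1+t)^{-3/2}$.
\end{theorem}

\begin{corollary}\label{C1}
The conclusions of Theorem \ref{T2} hold for every $F$ satisfying \eqref{F} whose energy per direction $\cI$ belongs to a fixed $C^4$-open set containing all the functions $\frac{\pi^4}{15}(\beta_*-u_*\cdot\sigma)^{-4}$, $|u_*|<\beta_*$.
\end{corollary}

\begin{remark}
The corollary constrains only one radial moment of $F$. The datum may be arbitrarily far from every equilibrium and from every radial function. For instance, it may occupy disjoint energy shells in different directions.
\end{remark}

\begin{remark}
The time scale in \eqref{rate} is sharp. If $\beta_0$ is not stationary, \eqref{conv} shows that $n^\eps$ is still at a distance of order one from equilibrium at times of order $\eps^{-4}$. In physical units these times are proportional to $T^{-9}$. Near a constant $\beta_*$, equation \eqref{L} damps the harmonics of degree $\ell$ at the rate
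\[
\tfrac\kappa8\,\beta_*^{-9}(\ell-1)\ell(\ell+1)(\ell+2).
\]
Thus the components with $\ell\ge2$ of the limit states of \cite{ET} are only metastable.
\end{remark}

\begin{remark}
The threshold $\eps_0$ depends on $F$. We do not prove that every smooth positive solution of \eqref{L} is global and convergent. By Theorem \ref{T2}, that statement about a scalar parabolic equation would give relaxation at low temperature for all data \eqref{F}.
\end{remark}

The proof has three main ingredients.

The first concerns the absorption of a phonon of small energy $x$. At equilibrium its rate is of order $x$, but only because two terms of order one cancel. For non radial functions this cancellation costs an angular derivative. We show that averaging over the azimuth of the collision gives a factor $\sqrt x$ with no loss of derivatives, which is exactly what the energy estimate needs (Lemma \ref{Lbil}).

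The second is a coercivity estimate that is uniform in $\eps$. It holds around temperatures with large angular variations, and it detects the dissipation of order $\eps^4$ (Lemma \ref{Lcoer}).

The third is a nonlinear decomposition of the solution, in which only the angular frequencies $\ell\le1/\eps$ of the temperature count as macroscopic. It gives stability over times $\eps^{-4}$ in a ball whose radius does not depend on $\eps$ (Proposition \ref{Pstab}).

Several tools are borrowed. The decomposition follows the micro--macro energy method \cite{LYY,Guo}. The use of a weaker weight at high energy is in the spirit of \cite{Ca,Mo}. The compactness argument for radial coercivity, and the separate treatment of small energies in the decay estimate, come from \cite{ET}. The comparison of gain and loss terms along a ray adapts an estimate of \cite{AGT}.

Section \ref{S2} contains the estimates on the collision operator. Section \ref{S3} treats the Cauchy problem and the collinear flow. Section \ref{S4} proves stability and the rate of decay, and Section \ref{S5} completes the proofs of the results above. The Appendix deals with resonant triangles, the amplitude $\mathcal M$, and Legendre polynomials.

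\section{Properties of the collision operator}\label{S2}

Constants never depend on $\eps\in[0,1]$. We write $\check x=\min(x,1)$. The letter $P$ denotes any factor of the form $C(1+x_3)^C$. By symmetry we may restrict $d\Sigma$ to $x_1\le x_2$ and double it. When we do so we write
\[
y=x_1\le z=x_2 .
\]
Put $r(x)=x^2(1+\eps x)^{-3/2-\gamma}$. This function is increasing and doubling, and
\begin{equation}\label{sizes}
\rho\asymp x^2(1+\eps x)^{-3/2},\quad \check x^2\lesssim r\lesssim\rho\lesssim x^2,\quad w\asymp r_1r_2r_3,\quad \nu_0\asymp\frac{xr^3}\rho .
\end{equation}
In particular $\nu\asymp x$ for $x\le1$, and $1\lesssim\nu\asymp\nu_0\lesssim x^5$ for $x\ge1$.

The operators $Z^\alpha$ act on $U$ and commute with $f\mapsto f_i$. Thus $\|f_i\|_{H^j(SO(3))}=\|f(x_i,\cdot)\|_{H^j(\Sx^2)}$ if both norms are defined through the $Z^\alpha$. On either manifold, Sobolev's inequalities give, for $|\alpha|=j\le3$,
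\begin{equation}\label{prod}
\|fh\|_{H^j}\lesssim\|f\|_{H^3}\|h\|_{H^j},\qquad \|Z^\alpha(fh)-fZ^\alpha h\|_{L^2}\lesssim\|f\|_{H^3}\|h\|_{H^{j-1}} .
\end{equation}

Let $\mathbb E_i$ be the mean over $U$ conditioned on $\sigma_i=\sigma$. Then $Q(n)=\cG[n]-\Gamma[n]n$, where
\begin{align*}
\rho\,\cG[n]&=\int_0^xw(s,x-s)\,\mathbb E_3(n_1n_2)\,ds+2\int_0^\infty w(x,s)\,\mathbb E_1(n_3+n_2n_3)\,ds,\\
\rho\,\Gamma[n]&=\int_0^xw(s,x-s)\,\mathbb E_3(1+n_1+n_2)\,ds+2\int_0^\infty w(x,s)\,\mathbb E_1(n_2-n_3)\,ds .
\end{align*}
We have $\mathbb E_if_j=A_{\theta_{ij}}f(x_j,\cdot)$. Here $\theta_{ij}$ is the angle between $\sigma_i$ and $\sigma_j$, and $A_\theta$ is the mean over circles of radius $\theta$. On harmonics of degree $\ell$, $A_\theta$ is multiplication by $P_\ell(\cos\theta)$.

The three directions of a triad lie on a great circle, whose oriented unit tangent we call $\mathbf t$. By Lemma \ref{Lgeo},
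\begin{equation}\label{angles}
\theta_{13}\lesssim\eps x_2,\quad \theta_{23}\lesssim\eps x_1,\qquad \theta_{13}=\eps x_2\big(\sqrt3+O(\eps P)\big),\quad\theta_{23}=\eps x_1\big(\sqrt3+O(\eps P)\big).
\end{equation}

\begin{lemma}\label{Lmac}
Let $b$ be a function on $\Sx^2$ and $i\in\{1,2,3\}$. Then
\begin{gather*}
\|\delta(xb)\|_{H^j(SO(3))}\le P\eps^2x_1x_2x_3\|b\|_{H^{j+2}},\\
\big\|\delta(xb)-\tfrac32\eps^2x_1x_2x_3\,\nabla^2b(\sigma_i)(\mathbf t,\mathbf t)\big\|_{H^j(SO(3))}\le P\eps^3x_1x_2x_3\|b\|_{H^{j+3}} .
\end{gather*}
\end{lemma}

\begin{proof}
It suffices to take $j=0$. Expand $b$ along the great circle at $\sigma_3$, using Taylor's formula with integral remainder. The points $\sigma_1$ and $\sigma_2$ have arclengths $\theta_{13}$ and $-\theta_{23}$. The term of order zero vanishes. Since $k_1\sin\theta_{13}=k_2\sin\theta_{23}$ and $k=x(1+O(\eps^2x^2))$, the coefficient of the first derivative is
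\[
x_1\theta_{13}-x_2\theta_{23}=O(\eps^3x_1x_2x_3^2).
\]
By \eqref{angles},
\[
x_1\theta_{13}^2+x_2\theta_{23}^2=\eps^2x_1x_2x_3\big(3+O(\eps P)\big),\qquad x_1\theta_{13}^3+x_2\theta_{23}^3\lesssim\eps^3x_1x_2x_3^2 .
\]
At any fixed arclength, the $l$-th derivative of $b$ along the circle has $L^2(dU)$ norm at most $C\|b\|_{H^l}$. Moving the Hessian from $\sigma_3$ to $\sigma_i$ costs $C\eps x_3\|b\|_{H^3}$.
\end{proof}

The next lemma collects the bounds needed for linear terms. For $\Theta\ge2a$ define
\[
\bar c_1=\frac{P\,y\,e^{-\Theta z}}{\check z^2},\quad \bar c_2=\frac{e^{-\Theta y}}{\check y},\quad \bar c_3=\frac1{\check y},\quad \bar\Lambda=\frac{Pe^{-\Theta x_3}}{\check y\check z^2},\qquad k_*=\frac{e^{-ay/2}}{1+z}.
\]
Note that $k_*\in L^2(dy\,dz)$.

\begin{lemma}\label{Llin}
Let $W(x)\asymp\check x^2e^{\Psi(x)}$ with $\Psi(0)=0$ and $2a\le\Psi'\le\Theta$. Then, for $y\le z$ and $i\ne j$,
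\begin{gather}
w\,\bar c_i\,(W_j/W_i)^{1/2}(\nu_i\rho_i\nu_j\rho_j)^{-1/2}\lesssim k_*,\label{k1}\\
w\,Pyz^2\Big[\bar c_i(W_i\nu_i\rho_i)^{-1/2}+\bar\Lambda\, W_i^{1/2}(\nu_i\rho_i)^{-1/2}+\bar\Lambda\, yz^2\Big]\lesssim e^{-az/4}k_* .\label{k2}
\end{gather}
Moreover, the integral of $w\bar c_i$ over the pairs $(y,z)$ with $x_i=x$ is $O(\nu(x)\rho(x))$.
\end{lemma}

\begin{proof}
Let $\{i,j\}=\{2,3\}$. Then $\bar c_i(W_j/W_i)^{1/2}\lesssim e^{-ay}/\check y$. By \eqref{sizes},
\begin{equation}\label{rr}
\frac{r(z)^2}{\nu(z)\rho(z)}\lesssim\frac1{(1+z)(1+r(z))}.
\end{equation}
Since $w\asymp r(y)r(z)^2$, this gives \eqref{k1}.

If $i=1$ or $j=1$, then $\bar c_i(W_j/W_i)^{1/2}\le Pe^{-az}/\check z$. As $w\le P\check y^2\check z^4$ and $\nu\rho\gtrsim\check x^3$, the left side of \eqref{k1} is at most $P\check y^{1/2}\check z^{3/2}e^{-az}$. The same two inequalities bound the left side of \eqref{k2} by $Pe^{-az}$.

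In the last assertion, the integral divided by $\rho$ is $O(\check x)$ for $i=1$. It is $O(r^2/\rho)$ for $i=2$, and $O(\nu_0+r^2/\rho)$ for $i=3$. We conclude by \eqref{rr}.
\end{proof}

We mostly use the case $\Theta=2a$, $W=v^2$, in the following form. Let $f^1,f^2,f^3,q$ be functions on triads such that
\[
\|f^i\|_{L^2(dU)}\le\bar c_i\,\|g(x_i,\cdot)\|_{H^j},\qquad \|q\|_{L^2(dU)}\le \mathfrak q\,\bar\Lambda\,yz^2 .
\]
Then the Cauchy--Schwarz inequality and Lemmas \ref{Lmac} and \ref{Llin} give
\begin{equation}\label{lin}
\Big|\int\big(f^1+f^2+f^3+q\big)\,\delta(v^2h-x\phi)\,d\Sigma\Big|\lesssim\big(\|g\|_{j,\nu}+\mathfrak q\big)\big(\|h\|_{0,\nu}+\eps^2\|\phi\|_{H^2}\big).
\end{equation}

On $y\le z$ put $B(f,g)=f_1(g_2-g_3)-f_2g_3$. The quadratic part of $J(g)$ is $B(g,g)$.

\begin{lemma}\label{Lbil}
For $|\alpha|\le j\le3$,
\[
\Big|\int Z^\alpha B(f,g)\,\delta(v^2h-x\phi)\,d\Sigma\Big|\lesssim\|f\|_3\,\|g\|_{j,\nu}\big(\|h\|_{0,\nu}+\eps^2\|\phi\|_{H^2}\big).
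\]
\end{lemma}

\begin{proof}
Put $\psi=v^2h$ and
\[
\tilde f=v\sqrt\rho\,\|f\|_{H^3},\qquad \tilde g=v\sqrt{\nu\rho}\,\|g\|_{H^j},\qquad \tilde h=v\sqrt{\nu\rho}\,\|h\|_{L^2}.
\]
These are functions in $L^2(dx)$. Products are estimated by \eqref{prod}.

\emph{The terms $f_1g_i\psi_l$ with $i,l\in\{2,3\}$.} We have $v_l/v_i\lesssim e^{ay}$ and $e^{ay}r(y)/(v\sqrt\rho)(y)\lesssim(1+r(y))^{1/2}$. By \eqref{rr}, these terms are at most
\[
C\iint\frac{\tilde f(y)\,\tilde g(x_i)\,\tilde h(x_l)}{(1+y)^{3/4}(1+z)^{1/4}}\,dy\,dz\lesssim\|\tilde f\|_{L^2}\|\tilde g\|_{L^2}\|\tilde h\|_{L^2}.
\]

\emph{The terms $f_2g_3\psi_l$, and all terms containing $\phi$.} The kernel multiplying $\tilde f\tilde g\tilde h$, or $\tilde f\tilde g\,\eps^2\|\phi\|_{H^2}$, is at most $Pe^{-az}$. This suffices since $y\le z$.

\emph{The term $f_1(g_2-g_3)\psi_1$.} After conditioning on $\sigma_1$ it equals $2\langle Z^\alpha(f\,\mathcal Lg),\psi\rangle$, where
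\[
\mathcal Lg(y)=\int_y^\infty\tilde w(y,z)\big[A_{\theta_{12}(y,z)}g(z)-A_{\theta_{13}(y,z)}g(y+z)\big]dz,\qquad \tilde w=\frac w{\rho(y)}.
\]
As $\check y\le\nu(y)$, it is enough to prove that
\begin{equation}\label{half}
\|\mathcal Lg(y)\|_{H^j}\lesssim\check y^{1/2}\,\|\tilde g\|_{L^2}.
\end{equation}
We have $\|g(z)\|_{H^j}\lesssim\tilde g(z)\check z^{-5/2}e^{-az}$ and $\tilde w\le P\check z^4$. So \eqref{half} is clear for $y\ge1$.

Let $y\le1$. The part $z<2y$ of the first term contributes $O(y^2\|\tilde g\|_{L^2})$. After a shift of $z$ in the second term, what remains is
\[
\int_{2y}^\infty\big[\tilde w(y,z)A_{\theta}-\tilde w(y,z-y)A_{\theta'}\big]g(z)\,dz,\qquad \theta=\theta_{12}(y,z),\quad\theta'=\theta_{13}(y,z-y).
\]
By (M) and Lemma \ref{Lgeo},
\begin{equation}\label{shift}
|\tilde w(y,z)-\tilde w(y,z-y)|\le Py\check z^3,\qquad|\theta-\theta'|\le P\eps y,\qquad\min(\theta,\theta')\ge\eps z/P .
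\end{equation}
Lemma \ref{Lleg} then gives $\|A_\theta-A_{\theta'}\|_{H^j\to H^j}\le P(y/z)^{1/2}$. Hence the integrand has norm at most $P(y\check z^{1/2}+y^{1/2}\check z)e^{-az}\tilde g(z)$, and \eqref{half} follows.
\end{proof}

We now describe the states around which we linearise. Differentiation and comparison constants are measured by a number $K\ge1$. A function $\Phi(x,\sigma)$ is called \emph{$K$-admissible} if:
\begin{itemize}
\item[(A1)] $\Phi(0,\sigma)=0$, $\partial_x\Phi\ge8a$, and $|\partial_xZ^\alpha\Phi|\le K$ for $|\alpha|\le4$;
\item[(A2)] $|\Phi-x\beta|\le K\eps x(1+x)^2$ for some $\beta:\Sx^2\to[8a,K]$;
\item[(A3)] $\|\delta\Phi\|_{H^3(SO(3))}\le K\eps^2x_1x_2x_3(1+x_3)^K$.
\end{itemize}
Put $N=\NN(\Phi)$, $M=N(1+N)$ and $\mu(\sigma)=\int Mx^2\rho\,dx$. Then
\begin{equation}\label{JN}
J(N)=-\Lambda\,\delta\Phi,\qquad\Lambda=\prod_{i=1}^3(1+N_i)\int_0^1e^{-(1-s)(\Phi_1+\Phi_2)-s\Phi_3}\,ds .
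\end{equation}
Also $J(N+g)=J(N)+\sum_ic_ig_i+B(g,g)$, with
\[
c_1=N_2-N_3,\qquad c_2=N_1-N_3,\qquad c_3=-(1+N_1+N_2).
\]
Let $V_\eps$ be the span of the spherical harmonics of degree at most $1/\eps$, and $\Pi$ the orthogonal projection onto it. For $\eps=0$ we set $\Pi=I$. The projections onto degrees $\le1$ and $\ge2$ are $\Pi_{\le1}$ and $\Pi_{\ge2}$. A superscript $b$ means that $\Phi$ is replaced by $\Phi+xb$.

\begin{lemma}\label{Lcoef}
Let $\Phi$ be $K$-admissible, and let $b\in V_\eps$ be small in $H^3$. Take $\Theta=2a$. Then the $H^3(SO(3))$ norms of $c_i^b$ and $\Lambda^b$ are $O(\bar c_i)$ and $O(\bar\Lambda)$. Those of $c^b_i-c_i$ and $\Lambda^b-\Lambda$ are $O(\|b\|_{H^3}\bar c_i)$ and $O(\|b\|_{H^3}\bar\Lambda)$.
\end{lemma}

\begin{proof}
We have $\Phi+xb\ge4ax$ and $|\NN^{(l)}(\varphi)|\lesssim\check\varphi^{-1-l}e^{-\varphi}$. Also $\|\Phi+xb\|_{H^3}\lesssim x$. The chain rule and \eqref{prod} give the claims for $c_2$, $c_3$ and $\Lambda$. For $c_1$ write
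\[
c_1^b=(\Phi_2^b-\Phi_3^b)\int_0^1\NN'\big((1-s)\Phi^b_2+s\Phi^b_3\big)\,ds .
\]
By (A1) and \eqref{angles}, $\|\Phi_2-\Phi_3\|_{H^3}\le Py$. Finally,
\[
\|(xb)_2-(xb)_3\|_{H^3}\lesssim y\|b\|_{H^3}+\eps yz\|b\|_{H^4}\le Py\|b\|_{H^3},
\]
because $b\in V_\eps$.
\end{proof}

The weight $1/M$ symmetrises the linearised operator, but at high energy it varies too quickly with the direction. For $R\ge1$ we use instead
\[
W(x,\sigma)=\frac1{M(x,\sigma)}\quad(x\le R),\qquad W(x,\sigma)=\frac{e^{2a(x-R)}}{M(R,\sigma)}\quad(x>R).
\]
Then $v^2\lesssim W\le C_Rv^2$ and $MW\lesssim1$, with implicit constants independent of $R$. Define
\[
\cA(g,b)=\int\Big(\sum_ic_ig_i-\Lambda\,\delta(xb)\Big)\,\delta(Wg-xb)\,d\Sigma .
\]

\begin{lemma}\label{Lcoer}
There are $C_0$ and $R_0$, depending only on $K$, $a$ and $\mm$, with the following property. Let $R\ge R_0$, let $0\le\eps\le\eps_0(R)$, and let $\Phi$ be $K$-admissible. If $b\in V_\eps$ and $\Pi\int gx\rho\,dx=0$, then
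\begin{equation}\label{coer}
\|g\|_{0,\nu}^2+\eps^4\|b\|_{H^2}^2\le C_0\Big(\cA(g,b)+\eps^4\|\Pi_{\le1}(\mu b)\|_{L^2}^2\Big).
\end{equation}
For $\eps=0$ we take $b=0$. In addition, $\Gamma[N]\ge\nu/C_0$.
\end{lemma}

\begin{proof}
Put $|g|^2=\langle g,W\nu g\rangle$ and $\dd^2=|g|^2+\eps^4\|b\|^2_{H^2}$. It suffices to bound $\dd^2$. In this proof $c$ and $C$ do not depend on $R$, and $o(1)$ tends to zero with $\eps$ for fixed $R$. For an interval $I$, $\|\cdot\|_I$ is the unweighted norm of $L^2(I\times\Sx^2)$.

\emph{Step 1: the diagonal part.} This is
\[
\int\big(c_1W_1g_1^2+c_2W_2g_2^2-c_3W_3g_3^2\big)d\Sigma=\langle g,W\Gamma[N]g\rangle .
\]
We have $-c_3\ge1$, which contributes at least $\nu_0$ to $\Gamma[N]$. If $x_1\le1\le x_2\le2$, then $\Phi_3-\Phi_2=\Phi_1-\delta\Phi\gtrsim x_1$. So $c_1\gtrsim x_1$ there, which contributes at least $c\check x$.

A negative $c_1$ or $c_2$ requires $\delta\Phi>\Phi_1$ or $\delta\Phi>\Phi_2$ respectively. By (A3) this forces $x_3\ge\eps^{-c}$. On $y\le z$ the negative parts of $c_1$ and $c_2$ are bounded by $C\bar c_1$ and $N_3$, which are exponentially small in $z$. They therefore contribute $o(1)\nu$.

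Hence $\Gamma[N]\ge c\nu$. Moreover, the diagonal part restricted to any set of triads is at least $-o(1)|g|^2$.

\emph{Step 2: the other terms.} We claim that their integral over $(y,z)\in S$ has absolute value at most
\begin{equation}\label{off}
\big(C\|k_*\|_{L^2(S)}+o(1)\big)\dd^2 .
\end{equation}
Since $W$ and $v^2$ are comparable for fixed $R$, Lemmas \ref{Llin} and \ref{Lcoef} give this bound with a constant $C_R$. So the part outside a large compact subset of $\{0<y\le z\}$, chosen depending on $R$, is as small as we wish.

On that compact set, (A1), (A2) and \eqref{angles} show that $c_i$, $\Lambda$ and $W_i$ differ by factors $1+o(1)$ from their values for the profile $x\beta$ with the constant $\beta=\beta(\sigma_3)$. For these values, \eqref{k1} and \eqref{k2} hold with $\Theta=\beta$ and $\Psi'\in\{\beta,2a\}$, uniformly in $R$. The Cauchy--Schwarz inequality gives \eqref{off}.

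We draw two consequences. First, choose a compact interval $I_0\subset(0,\infty)$ so that the triads not contained in $I_0$ contribute little to \eqref{off}. For $R\ge\max I_0$, Step 1 then gives
\begin{equation}\label{gard}
\dd^2\le C\big(\cA+\|g\|_{I_0}^2+\eps^4\|b\|_{H^2}^2\big).
\end{equation}
Second, differentiate \eqref{JN} with respect to $\Phi_i$ and use (A3). On $x_3\le R$ we get $c_i=\pm(\Lambda/M_i)(1+o(1))$, with the signs of $\delta$. Put $h=g/M-xb$. By \eqref{lin}, \eqref{off} and Step 1,
\begin{equation}\label{pos}
\int_{x_3\le R}\Lambda|\delta h|^2d\Sigma\le\cA+\big(C\|k_*\|_{L^2(x_3>R)}+o(1)\big)\dd^2 .
\end{equation}

\emph{Step 3: use of the constraint.} Let $I=[l,L]\supset I_0$, with $L\ge5l$. Let $D_I$ and $\lambda$ be as in Lemma \ref{Lang}. That lemma gives a decomposition $h=x\,d(\sigma)+h'$ on $I$ such that
\[
\|\lambda\Pi_{\ge2}d\|_{L^2}^2\le C_ID_I(h),\qquad\|h'\|_I^2\le C_I\mathcal H,\qquad \mathcal H:=D_I(h)+\eps^4\big(\|b\|_{L^2}^2+|g|^2\big).
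\]
Put $\bar b=b+d$, so that $g=M(x\bar b+h')$ on $I$. With $\mu_I=\int_IMx^2\rho\,dx\asymp1$, the constraint on $g$ reads
\[
\Pi(\mu_I\bar b)=-\Pi\int_IMh'x\rho\,dx-\Pi\int_{I^c}gx\rho\,dx .
\]
The last term has norm at most $\varpi_I|g|$, where $\varpi_I^2=C\int_{I^c}x^2\rho\,(v^2\nu)^{-1}dx$. This tends to zero as $I$ increases to $(0,\infty)$. Also $(1-\Pi)\bar b=(1-\Pi)d$, and $\lambda=1$ on these frequencies. Testing the constraint with $\Pi\bar b$, we obtain
\[
\|\bar b\|_{L^2}\le C_I\mathcal H^{1/2}+C\varpi_I|g| .
\]
Now $\|g\|_{I_0}\le C(\|\bar b\|_{L^2}+\|h'\|_I)$. Since $b=\bar b-d\in V_\eps$,
\[
\eps^2\|\Pi_{\ge2}b\|_{H^2}\le C\big(\|\lambda\Pi_{\ge2}d\|_{L^2}+\|\bar b\|_{L^2}\big).
\]
Insert these bounds in \eqref{gard}, and fix $I$ so large that the term with $\varpi_I$ is absorbed. For small $\eps$ this gives
\begin{equation}\label{almost}
\dd^2\le C\cA+C'\big(D_I(h)+\eps^4\|b\|^2_{L^2}\big).
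\end{equation}

\emph{Step 4: conclusion.} Since $\mu\asymp1$, we have $\|b\|_{L^2}\lesssim\|\Pi_{\ge2}b\|_{L^2}+\|\Pi_{\le1}(\mu b)\|_{L^2}$. Moreover
\[
\eps^2\|\Pi_{\ge2}b\|_{L^2}\le\|\lambda\Pi_{\ge2}d\|_{L^2}+\eps^2\|\bar b\|_{L^2}\lesssim D_I(h)^{1/2}+\eps^2\dd .
\]
So in \eqref{almost} we may replace $b$ by $\Pi_{\le1}(\mu b)$. For $R\ge L$, $D_I(h)$ is at most $C_I$ times the right side of \eqref{pos}. Taking $R$ large and then $\eps$ small proves \eqref{coer}.
\end{proof}

\section{Existence and uniqueness of solutions}\label{S3}

Write $\mathcal Y_{t_1}=C([0,t_1];X)\cap L^2(0,t_1;X_+)$. Let $X_+^*$ be the dual of $X_+$ for the scalar product of $X$.

\begin{proposition}\label{Ploc}
Let $0\le\eps\le1$. Every non negative datum in $X$ gives rise to a unique solution, on a time interval bounded below in terms of the norm of the datum. This solution conserves energy and momentum.

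Suppose that $\tilde n\in\mathcal Y_{t_1}$ has the same datum and solves \eqref{Q} up to a source of norm $s$ in $L^2(0,t_1;X_+^*)$. If $s$ is small, then $n$ exists on $[0,t_1]$ and $\|n-\tilde n\|_{\mathcal Y_{t_1}}\le Cs$. The threshold for $s$ and the constant $C$ depend on $t_1$ and $\|\tilde n\|_{\mathcal Y_{t_1}}$, but not on $\eps$.
\end{proposition}

\begin{proof}
If $\partial_tn+\nu_0n=S$, the energy inequality gives, for $t_1\le1$,
\[
\|n\|_{\mathcal Y_{t_1}}\lesssim\|n(0)\|_3+\|S\|_{L^2(0,t_1;X_+^*)} .
\]
Repeat the proof of Lemma \ref{Lbil} with $1+\nu$ in place of $\nu$. No cancellation is then needed, so every monomial of $B$ can be estimated separately. Each estimate has a spare factor $(1+x)^{-1/4}$ on $g$. By \eqref{k1}, the same holds for the linear part of $\cG$, since $(1+z)^{1/4}k_*\in L^2$. As $\nu\lesssim(1+x)^5$,
\[
\|(1+x)^{-1/4}g\|_{X_+}\lesssim\|g\|_X^{1/10}\|g\|_{X_+}^{9/10}.
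\]
Hence each linear or bilinear term of $Q(n)+\nu_0n$ maps $\mathcal Y_{t_1}$, or $\mathcal Y_{t_1}\times\mathcal Y_{t_1}$, into $L^2(0,t_1;X_+^*)$ with norm $O(t_1^{1/20})$.

For small $t_1$ it follows that the map $n\mapsto n'$, defined by $\partial_tn'+\Gamma[n]n'=\cG[n]$ and the initial datum, is a contraction on a ball of $\mathcal Y_{t_1}$. For a.e.\ $x$ this is a linear ordinary differential equation, so the map preserves non negativity.

Uniqueness and the last assertion follow by applying the same bounds to differences on successive short intervals. The test functions $x$ and $k\sigma$ are allowed in \eqref{Q}, and $\delta$ annihilates them.
\end{proof}

\begin{proposition}\label{Pcol}
Let $\eps=0$ and assume \eqref{F}. There is $a_1>0$ such that the solution $n^0$ is global and
\begin{equation}\label{colb}
|Z^\alpha n^0(t,x,\sigma)|\le C_{\alpha,t_1}\,x^{-1}e^{-a_1x}\qquad(0\le t\le t_1)
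\end{equation}
for all $\alpha$ and $t_1$. If $a<a_1$ and $16a\le\min\beta_0$, then $\|n^0(t)-\NN(x\beta_0)\|_3\to0$.
\end{proposition}

\begin{proof}
The direction $\sigma$ is now a parameter. Drop the superscript, and put $f=x^2n$ and $m_j=\int x^jf\,dx$. Then $m_1=\cI(\sigma)$ is conserved, and $\Gamma[n]=x^5/30+\Gamma_1$, with
\begin{gather*}
\cG[n]=\int_0^xf(s)f(x-s)\,ds+2\int_0^\infty f(x+s)\big(s^2+f(s)\big)\,ds,\\
\Gamma_1=4\int_0^x(x^2+s^2)f(s)\,ds+8x\int_x^\infty sf(s)\,ds\ \ge\ 8m_1x .
\end{gather*}
Let $0<a_1<a_0$ and $Y=\sup_xxe^{a_1x}|n|$. Then
\[
xe^{a_1x}\big(|\cG[n]|+|\Gamma_1n|\big)\lesssim(Y+Y^2)(1+x^4),\qquad\sup_x\int_0^t(1+x^4)e^{-sx^5/30}ds\to0\quad(t\to0).
\]
So the problem is locally well posed in the norm $Y$, with smooth dependence on the datum, hence on $\sigma$. To obtain \eqref{colb} it suffices to bound $Y$.

\emph{Step 1: a bound for $xn$.} Test the equation with $x^2$ and discard the negative quadratic terms:
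\[
\frac{dm_2}{dt}\le4(m_1m_3+m_2^2)-\frac{m_7}{70}.
\]
H\"older's inequality gives $m_2^2\le m_1m_3$, $m_3\le m_1^{2/3}m_7^{1/3}$ and $m_7\ge m_2^6/m_1^5$. Hence $m_2\le\bar m$ for all time, uniformly in $\sigma$.

Let $S$ be the supremum of $xn$ on a time interval $[0,t]$. Then $f\le Sx$, and
\[
x\,\cG[n]\le S\int_0^x(3x^2+xs)f(s)\,ds+2S\int_x^\infty x(x+s)f(s)\,ds+2\bar mx\le\Big(\frac78S+\frac{\bar m}{4m_1}\Big)\Gamma_1 .
\]
It follows that
\[
xn\le S_0:=\max\Big(\sup xe^{a_0x}F,\ \frac{2\bar m}{\min\cI}\Big).
\]
This constant does not depend on $a_1$.

\emph{Step 2: the tail.} Put $\bar Y=2e^{10}S_0$ and choose $a_1\le1/(4\bar Y)$. Suppose that $Y\le\bar Y$ on $[0,t]$. For $a_1x\ge10$, direct integration gives
\[
xe^{a_1x}\cG[n]\le\frac{\bar Y^2x^4}5+\bar Y\Big(\frac{4x^2}{a_1^3}+\frac{12x}{a_1^4}\Big)\le\frac{x^5}{60}\bar Y .
\]
Hence $xe^{a_1x}n\le\bar Y/2$ for those $x$. For $a_1x\le10$ the same bound follows from Step 1. By the local theory, $n$ is global and $Y\le\bar Y/2$ for all time.

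\emph{Step 3: convergence along a sequence.} Fix $\sigma$. The entropy
\[
\int\big[(1+n)\log(1+n)-n\log n\big]x^2dx
\]
is bounded. Its derivative is obtained by testing with $\log(1+1/n)$. This is legitimate because the loss terms are integrable and the gain terms have a sign. Put $q=(n/(1+n))^{1/2}$. Since $(s-s')\log(s/s')\ge4(\sqrt s-\sqrt{s'})^2$, we get
\[
\int_0^\infty\!\!\iint w\,(q_1q_2-q_3)^2\,dx_1dx_2\,dt<\infty .
\]
Choose $t_j\to\infty$ such that the inner integral tends to zero and $q(t_j)$ has a weak-$*$ limit $q_\infty$. By conservation of energy and Step 2, $\int_Iq_\infty>0$ for some compact interval $I\subset(0,\infty)$. Now
\[
q(t_j,x)\int_Iq(t_j,s)\,ds-\int_Iq(t_j,x+s)\,ds\longrightarrow0\quad\text{in }L^2_{\rm loc}(0,\infty),
\]
and the second integral converges locally uniformly. So $q(t_j)\to q_\infty$ in $L^2_{\rm loc}$, the limit is continuous, and $q_\infty(x+s)=q_\infty(x)q_\infty(s)$. Thus $q_\infty=e^{-\beta x/2}$, and $\beta>0$ by Step 2. By dominated convergence, $n(t_j)\to\NN(\beta x)$ in $L^2(v^2x^2dx)$. The energy gives $\beta=\beta_0(\sigma)$.

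\emph{Step 4: full convergence.} Put $g=n-\NN(x\beta_0)$. Then $\int Z^\alpha g\,x^3dx=0$ for all $\alpha$ and $\sigma$. For each fixed $\sigma$ we apply Lemmas \ref{Lbil} and \ref{Lcoer} to functions of $x$ alone, with the profile $\beta_0(\sigma)x$. We denote the corresponding norms by $\|\cdot\|$ and $\|\cdot\|_\nu$. As long as $\|g\|$ is small,
\[
\frac d{dt}\int g^2Wx^2dx+c\|g\|_\nu^2\le0 .
\]
So for small $\eta$ the open sets $\{\sigma:\int g^2Wx^2dx<\eta\}$ increase with $t$. By Step 3 they cover the sphere. Hence $\|g(t)\|\to0$ uniformly in $\sigma$, and $\int_0^\infty\|g\|_\nu^2dt$ is uniformly bounded.

Next apply $Z^\alpha$ to the equation. The derivatives of the $c_i$ with respect to $\beta$ obey the bounds $\bar c_i$. Suppose that the derivatives of $g$ of lower order are bounded. Then \eqref{lin} and the same two lemmas give, for large $t$,
\[
\frac d{dt}\int|Z^\alpha g|^2Wx^2dx+c\|Z^\alpha g\|_\nu^2\le C\|g\|_\nu^2\|Z^\alpha g\|^2+C\sum_{|\alpha'|<|\alpha|}\|Z^{\alpha'}g\|_\nu^2 .
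\]
By Gronwall's lemma and induction, $\sup_t\|Z^\alpha g\|$ and $\int_0^\infty\|Z^\alpha g\|_\nu^2dt$ are bounded uniformly in $\sigma$. Thus $\|g\|_4$ is bounded and $\|g\|_0\to0$. Interpolation gives $\|g\|_3\to0$.
\end{proof}

\section{Stability and rate of decay}\label{S4}

\begin{proposition}\label{Pstab}
There are $\eta_0,\eps_0,C>0$, depending only on $K$, $a$ and $\mm$, such that the following holds for $0<\eps\le\eps_0$. Let $\Phi(t)$ be $K$-admissible on a time interval starting at $t_0$, and let $N=\NN(\Phi)$. Let $n$ be a solution, and put $\eta_{\rm in}=\|n(t_0)-N(t_0)\|_3$.

(a) Put $\mathcal E=Q(N)-\partial_tN$, and suppose that
\begin{equation}\label{res}
|Z^\alpha\partial_t\Phi|\le K\eps^4x\ \ (|\alpha|\le3),\qquad\Big\|\frac{\mathcal E}\nu\Big\|_{3,\nu}\le K\eps^3,\qquad\Big\|\int\mathcal Ex\rho\,dx\Big\|_{H^3}\le K\eps^5 .
\end{equation}
Then $n$ exists and satisfies
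\[
\|n(t)-N(t)\|_3\le C(\eta_{\rm in}+\eps)\,e^{C\eps^4(t-t_0)}
\]
for as long as the right side is at most $\eta_0$.

(b) Suppose that $N$ is an equilibrium with the same energy and momentum as $n$, and that $C\eta_{\rm in}\le\eta_0$. Then $n$ is global and $\|n(t)-N\|_3\le C\eta_{\rm in}$. If moreover $xn\le C_1$ for $x\le1$ and $t\ge t_0$, then
\[
\|n(t)-N\|_0\le C'\big(1+\eps^4(t-t_0)\big)^{-3/2},
\]
where $C'$ depends also on $C_1$.
\end{proposition}

\begin{proof}
We treat both cases together, with $\iota=1$ in case (a) and $\iota=0$ in case (b). In case (b), $\delta\Phi$, $\partial_t\Phi$ and $\mathcal E$ vanish. By Proposition \ref{Ploc} and continuity, it suffices to prove the bounds on an interval where $\|n-N\|_3$ is small.

\emph{Step 1: decomposition.} Let $\tilde\mu\ge c$ be bounded in $H^3$. Then $\Pi\tilde\mu\Pi$ is invertible on $V_\eps$ in the norms $H^s$, $s=-3,\dots,3$, uniformly in $\eps$. For $s=0$ this is positivity. For $s>0$ it follows by induction from \eqref{prod}, and for $s<0$ by duality.

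The map $b\mapsto\Pi\int N^bx\rho\,dx$ has derivative $-\Pi\mu^b\Pi$. By the inverse function theorem in $(V_\eps,H^3)$, there is a unique small $b(t)\in V_\eps$ such that
\[
n=N^b+g,\qquad\Pi\int gx\rho\,dx=0 .
\]
Moreover $\eta:=\|b\|_{H^3}+\|g\|_3\asymp\|n-N\|_3$. The equation becomes
\begin{equation}\label{mm}
\partial_tg-xM^b\partial_tb=\mathcal S:=Q(n)-Q(N)+\mathcal E+(M^b-M)\partial_t\Phi .
\end{equation}
For $0\le j\le3$ put
\[
\dd_j^2=\|g\|_{j,\nu}^2+\eps^4\|b\|_{H^{j+2}}^2,\qquad\dd_{-1}=0,\qquad\mathfrak r=\iota(\eps^2\eta+\eps^3),\qquad\ee_j=\dd_j+\mathfrak r .
\]

\emph{Step 2: the right side.} By \eqref{JN},
\[
J(n)-J(N)=\sum_ic_i^bg_i-\Lambda^b\delta(xb)-(\Lambda^b-\Lambda)\,\delta\Phi+B(g,g).
\]
Let $|\alpha|=j$ and $\psi=v^2h-x\phi$, and put $[\psi]=\|h\|_{0,\nu}+\eps^2\|\phi\|_{H^2}$. We claim that
\begin{equation}\label{rhs}
\langle Z^\alpha\mathcal S,\psi\rangle=-\int\Big(\sum_ic_i(Z^\alpha g)_i-\Lambda\,\delta(xZ^\alpha b)\Big)\delta\psi\,d\Sigma+O\big((\eta\dd_j+\dd_{j-1}+\mathfrak r)[\psi]\big).
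\end{equation}
Indeed, use \eqref{prod}, \eqref{lin} and Lemmas \ref{Lmac} and \ref{Lcoef}. Replacing $c_i^b,\Lambda^b$ by $c_i,\Lambda$ costs $\eta\dd_j[\psi]$. Commuting $Z^\alpha$ with $c_i$ and $\Lambda$ costs $\dd_{j-1}[\psi]$. The term with $\delta\Phi$ costs $\iota\eps^2\eta[\psi]$, by (A3). The term $B(g,g)$ costs $\eta\dd_j[\psi]$, by Lemma \ref{Lbil}. The last two terms of $\mathcal S$ cost $\mathfrak r[\psi]$, by \eqref{res}. This proves \eqref{rhs}.

In particular $|\langle Z^\alpha\mathcal S,\psi\rangle|\lesssim\ee_j[\psi]$. Taking $\psi=x\phi$ with $\phi\in V_\eps$ in \eqref{mm} gives $\|\Pi(\mu^b\partial_tb)\|_{H^{j-2}}\lesssim\eps^2\ee_j$. By Step 1, and since $\partial_tb\in V_\eps$,
\begin{equation}\label{bt}
\|\partial_tb\|_{H^{j-2}}\lesssim\eps^2\ee_j,\qquad\|\partial_tb\|_{H^j}\lesssim\ee_j .
\end{equation}
No constant so far depends on $R$.

\emph{Step 3: the energy.} Apply $Z^\alpha$ to \eqref{mm} and test with $\psi=WZ^\alpha g-xZ^\alpha b$. Then $[\psi]\le C_R\dd_j$, and the main term in \eqref{rhs} is $-\cA(Z^\alpha g,Z^\alpha b)$. The constraint gives $\langle Z^\alpha\partial_tg,xZ^\alpha b\rangle=0$. So the left side equals
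\begin{equation}\label{lhs}
\langle\partial_tZ^\alpha g,WZ^\alpha g\rangle+\int Z^\alpha(\mu^b\partial_tb)\,Z^\alpha b\,d\sigma-\langle Z^\alpha(xM^b\partial_tb),WZ^\alpha g\rangle .
\end{equation}
We compare it with $\frac12\frac d{dt}E_\alpha$, where
\[
E_\alpha=\langle Z^\alpha g,WZ^\alpha g\rangle+\int\mu^b|Z^\alpha b|^2d\sigma .
\]

In the first term of \eqref{lhs}, the error is at most $C_R\,\iota\eps^4\eta^2$, since $|\partial_tW|\le C_R\,\iota\eps^4W$.

In the second term, the commutator with $\mu^b$ appears only for $j\ge1$. Integrating by parts and using \eqref{bt}, it is at most
\[
C\|\partial_tb\|_{H^{j-3}}\|Z^\alpha b\|_{H^2}\lesssim\ee_{j-1}\dd_j .
\]
Next, $\partial_t\mu^b=\mu'\partial_tb+O(\iota\eps^4)$ with $\mu'$ bounded in $H^3$. The integral $\int\mu'\partial_tb\,|Z^\alpha b|^2d\sigma$ is bounded by a constant times
\[
\|\partial_tb\|_{H^{-2}}\|Z^\alpha b\|_{H^2}^2\quad(j\le1),\qquad\|\partial_tb\|_{L^2}\|Z^\alpha b\|_{L^2}\|Z^\alpha b\|_{H^2}\quad(j\ge2).
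\]
In both cases this is $O(\eta\,\ee_j\dd_j)$.

In the third term, the commutator with $M^b$ again appears only for $j\ge1$, and it is at most $C_R\ee_{j-1}\dd_j$. Because of the constraint, the rest equals
\[
\langle x(M^bW-1)Z^\alpha\partial_tb,Z^\alpha g\rangle .
\]
The part containing $(M^b-M)W$ is at most $C_R\eta\,\ee_j\dd_j$. The function $MW-1$ is bounded and vanishes for $x\le R$. Its contribution is therefore at most $Ce^{-aR/2}\ee_j\dd_j$, with $C$ independent of $R$.

Let $E_j=\sum_{|\alpha|=j}E_\alpha$. Apply Lemma \ref{Lcoer} to each pair $(Z^\alpha g,Z^\alpha b)$. Fix $R$ so large that the last error is absorbed, which is possible because $C_0$ does not depend on $R$. For small $\eta$ we obtain
\begin{equation}\label{Ej}
\frac{dE_j}{dt}+c\,\dd_j^2\le C\dd_{j-1}^2+C\iota(\eps^4\eta^2+\eps^6)+C\eps^4\sum_{|\alpha|=j}\|\Pi_{\le1}(\mu Z^\alpha b)\|_{L^2}^2 .
\end{equation}

\emph{Step 4: the lowest modes.} For $j\ge1$ the last term of \eqref{Ej} is $O(\dd_{j-1}^2)$. For $j=0$ in case (a) it is $O(\eps^4\eta^2)$.

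For $j=0$ in case (b) we use $\langle n-N,x\rangle=0$ and $\langle n-N,k\sigma\rangle=0$. We have $k=x+O(\eps^2x^3)$, and $g$ is orthogonal to $x$ and $x\sigma$. Also $N^b-N=-xMb+O(b^2e^{-2ax}/\check x)$. Therefore
\[
\|\Pi_{\le1}(\mu b)\|_{L^2}\lesssim(\eta+\eps^2)\|b\|_{L^2}+\eps^2\|g\|_{0,\nu},
\]
and the term is absorbed by $c\,\dd_0^2$.

Now put $E=\sum_{j=0}^3\vartheta^jE_j$ with a small constant $\vartheta>0$. Then $E\asymp\eta^2$ and
\[
\frac{dE}{dt}\le C\iota(\eps^4E+\eps^6).
\]
This proves (a) and the first part of (b).

\emph{Step 5: the rate.} In case (b) we have also shown that $dE_0/dt\le-c\,\dd_0^2$. If $xn\le C_1$ for $x\le1$, then $|g|\lesssim1/x$ there. Hence $\|g\mathbf 1_{x<\zeta}\|_0^2\lesssim\zeta^3$ for $\zeta\le1$. Since $\nu\ge\zeta$ on $x\ge\zeta$,
\[
\frac{dE_0}{dt}\le-c\zeta E_0+C\zeta^4\qquad\text{for every }0<\zeta\le\eps^4 .
\]
Take $\zeta=4/(cs)$ with $s=t-t_0+4/(c\eps^4)$. Then $\frac d{dt}(s^4E_0)\le C$, and so $E_0\lesssim(1+\eps^4(t-t_0))^{-3}$. Finally $\|n-N\|_0^2\lesssim E_0$.
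\end{proof}

The next lemma provides the approximate solution, and shows where \eqref{L} comes from.

\begin{lemma}\label{Lapp}
Let $\beta\ge16a$ be a smooth solution of \eqref{L} on $[0,\tau_*]$. For $0\le t\le\tau_*\eps^{-4}$ put
\[
\Phi(t,x,\sigma)=x\beta+\frac{\eps^2x^3}{4(1+\eps x^2)}\,\Delta\beta,\qquad\beta=\beta(\eps^4t,\sigma).
\]
There is $K$ such that, for all small $\eps$, $\Phi$ is $K$-admissible and satisfies \eqref{res}. Moreover $\|\NN(\Phi)-\NN(x\beta)\|_3\lesssim\eps$.
\end{lemma}

\begin{proof}
Conditions (A1) and (A2), the first bound in \eqref{res}, and the last assertion are immediate. All expansions below remain valid after applying any $Z^\alpha$.

Since $\delta(x^3)=-3x_1x_2x_3$, \eqref{angles} shows that $\delta$ of the second term of $\Phi$ equals
\[
-\tfrac34\eps^2x_1x_2x_3\,\Delta\beta(\sigma_i)+O(\eps^3Px_1x_2x_3).
\]
This cancels the trace in Lemma \ref{Lmac}. So for each $i$,
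\[
\delta\Phi=\tfrac32\eps^2x_1x_2x_3\,(\nabla^2\beta)^\circ(\sigma_i)(\mathbf t,\mathbf t)+O(\eps^3Px_1x_2x_3),
\]
which gives (A3). Put $\Lambda_0(\beta)=\frac18\prod_l\sinh(\beta x_l/2)^{-1}$. By \eqref{JN},
\begin{equation}\label{flux}
-J(N)=\tfrac32\eps^2x_1x_2x_3\,\Lambda_0(\beta(\sigma_i))\,(\nabla^2\beta)^\circ(\sigma_i)(\mathbf t,\mathbf t)+O\big(\eps^3Pe^{-8ax_3}\big).
\end{equation}
Given $\sigma_i$, the vector $\mathbf t$ is uniformly distributed on the unit circle of the tangent plane. Hence $\mathbb E_i$ annihilates the leading term, and $|Z^\alpha Q(N)|\lesssim\eps^3e^{-4ax}$. Also $|Z^\alpha\partial_tN|\lesssim\eps^4e^{-4ax}/\check x$. This gives the second bound in \eqref{res}.

Let $H$ and $H'$ be symmetric $2\times2$ matrices, with $H$ trace free. The mean of $H(\mathbf t,\mathbf t)H'(\mathbf t,\mathbf t)$ is $\frac14H\!:\!H'$. Also $w=(x_1x_2x_3)^2(1+O(\eps P))$. Lemma \ref{Lmac} and \eqref{flux} now give
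\[
\langle Q(N),x\phi\rangle=\frac{9\eps^4}{16}\int\Big[\iint(x_1x_2x_3)^4\Lambda_0(\beta)\,dx_1dx_2\Big](\nabla^2\beta)^\circ\!:\!\nabla^2\phi\,d\sigma+O(\eps^5\|\phi\|_{H^3}).
\]
By scaling, $\frac9{16}$ times the bracket equals $\frac{\pi^4}{15}\kappa\beta^{-14}$. On the other hand,
\[
\langle\partial_tN,x\phi\rangle=\frac{\pi^4\eps^4}{15}\int\partial_\tau(\beta^{-4})\,\phi\,d\sigma+O(\eps^5\|\phi\|_{L^2}).
\]
By \eqref{L}, $\int\mathcal Ex\rho\,dx$ is $O(\eps^5)$ in $H^{-3}$. The same computation applies to its derivatives $Z^\alpha$, $|\alpha|\le6$, which fall on the smooth expansion \eqref{flux}. This gives the third bound in \eqref{res}.
\end{proof}

\begin{lemma}\label{LIR}
For $x\le1$ and all $\sigma$,
\[
|\cG[n]|\lesssim\|n\|_3+\|n\|_3^2,\qquad|\Gamma[n]-\Gamma[n']|\lesssim x\,\|n-n'\|_3 .
\]
\end{lemma}

\begin{proof}
For $f\in X$ we have $\|f(s,\cdot)\|_{C^1}\lesssim\tilde f(s)\check s^{-2}e^{-as}$, with $\|\tilde f\|_{L^2}=\|f\|_3$. The first bound then follows from the Cauchy--Schwarz inequality.

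The difference $\Gamma[n]-\Gamma[n']$ is linear in $f=n-n'$. The values $f(s,\cdot)$ with $s\le2x$ contribute $O(x^{5/2}\|f\|_3)$. For the others we shift the variable as in the proof of \eqref{half}, with $y=x$. We then use \eqref{shift} and the elementary bound $\|(A_\theta-A_{\theta'})f\|_{L^\infty}\le|\theta-\theta'|\,\|f\|_{C^1}$.
\end{proof}

\section{Proofs of Proposition \ref{PL} and Theorems \ref{T1} and \ref{T2}}\label{S5}

\begin{proof}[Proof of Proposition \ref{PL}]
On $\Sx^2$ we have $\operatorname{div}\operatorname{div}(\nabla^2b)^\circ=\frac12\Delta(\Delta+2)b$. So \eqref{L} takes the form
\[
\partial_\tau\beta=-\tfrac\kappa8\beta^{-9}\Delta^2\beta+\mathcal F(\beta,\nabla\beta,\nabla^2\beta,\nabla^3\beta),
\]
with $\mathcal F$ smooth for $\beta>0$. Such quasilinear parabolic equations on a closed manifold have a unique smooth solution for short time \cite{MM}.

The same identity shows that $(\nabla^2b)^\circ=0$ exactly when $b$ has degree at most one. This gives the conservation laws. Multiplying the stationary equation by $\beta$, it also gives the stationary solutions.

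For the last assertion we use the generalised principle of linearised stability \cite[Theorem 2.1]{PSZ}. It concerns a quasilinear parabolic problem with maximal $L^p$ regularity, and an equilibrium with three properties:
\begin{itemize}
\item the nearby equilibria form a $C^1$ manifold, whose tangent space is the kernel of the linearised operator;
\item zero is a semisimple eigenvalue of that operator;
\item the rest of its spectrum lies in the open stable half plane.
\end{itemize}
The conclusion is that solutions starting close to this equilibrium in the trace space are global, and converge in that space to an equilibrium.

We take $p>6$ and the spaces $W^{4,p}\subset L^p$. The trace space is $W^{4-4/p,p}\subset C^3$. At a stationary solution $\bar\beta$ the linearised equation is
\[
\partial_\tau b=-\tfrac\kappa4\bar\beta^5\operatorname{div}\operatorname{div}\big(\bar\beta^{-14}(\nabla^2b)^\circ\big).
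\]
This operator is elliptic, and it is self-adjoint and non positive in $L^2(\bar\beta^{-5}d\sigma)$. Its kernel consists of the functions of degree at most one. So the three properties hold. The solution remains smooth by parabolic regularity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $a<a_1$ and $16a\le\min_{[0,\tau_*]\times\Sx^2}\beta$. Part (i) is Proposition \ref{Pcol}. Since $\rho\lesssim x^2$, the convergence in (i) also holds in the norms with $\eps>0$, uniformly in $\eps$.

Let $N=\NN(\Phi)$ and $K$ be given by Lemma \ref{Lapp}. Fix a small $\eta>0$, and choose $t_1$ such that
\[
\|n^0(t)-\NN(x\beta_0)\|_3\le\eta\qquad\text{for }t\ge t_1 .
\]
The relation $x_3=x_1+x_2$ does not depend on $\eps$. The angles of a triad are $O(\eps x_3)$, and the weights $w/\rho_i$ differ from their values at $\eps=0$ by factors $1+O(\eps P)$. By \eqref{colb}, the function $n^0$ therefore solves \eqref{Q} on $[0,t_1]$ up to a source $S$ with
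\[
|Z^\alpha S|\le C_{t_1}\,\eps\,(1+x)^Cx^{-1}e^{-a_1x},\qquad|\alpha|\le3 .
\]
By Proposition \ref{Ploc}, $n^\eps$ exists on $[0,t_1]$ for small $\eps$, and $\|n^\eps-n^0\|_3\le C_{t_1}\eps$ there. On this interval we also have $\|\NN(x\beta(\eps^4t))-\NN(x\beta_0)\|_3\le C_{t_1}\eps^4$.

It follows that $\|n^\eps(t_1)-N(t_1)\|_3\le2\eta$ for small $\eps$. The constants in Proposition \ref{Pstab} do not depend on $\eta$ or $t_1$. So, if $\eta$ is small enough, part (a) of that proposition extends $n^\eps$ to $[0,\tau_*\eps^{-4}]$, with
\begin{equation}\label{close}
\|n^\eps(t)-N(t)\|_3\le C(2\eta+\eps)e^{C\tau_*}\qquad(t_1\le t\le\tau_*\eps^{-4}).
\end{equation}
Hence the upper limit in \eqref{conv} is $O(\eta)$. Since $\eta$ is arbitrary, \eqref{conv} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\beta_\infty=\beta_*-u_*\cdot\sigma$ be the limit of $\beta$. Then $\inf_{\tau,\sigma}\beta>0$, and we fix $a<a_1$ with $16a\le\inf\beta$.

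\emph{The equilibrium.} Consider the map
\[
(\beta',u')\longmapsto\big\langle\NN(\beta'x-k\,u'\cdot\sigma),\,(x,k\sigma)\big\rangle\in\RR^4 .
\]
Near $(\beta_*,u_*)$ it is of class $C^1$, and it depends continuously on $\eps\ge0$ together with its derivative. At $\eps=0$ this derivative is, up to signs, a Gram matrix of the independent functions $x$ and $x\sigma$. So it is invertible. By the conservation laws of \eqref{L}, the value of the map at $(\beta_*,u_*)$ for $\eps=0$ is
\[
\int(1,\sigma)\,\cI\,d\sigma=\lim_{\eps\to0}\langle F,(x,k\sigma)\rangle .
\]
The implicit function theorem gives $(\beta_\eps,u_\eps)\to(\beta_*,u_*)$ such that $n_\infty^\eps$ has the energy and momentum of $F$. We have $\|n^\eps_\infty-\NN(x\beta_\infty)\|_3\to0$. The profile $\beta_\eps x-k\,u_\eps\cdot\sigma$ is $K$-admissible, with $K$ depending only on $\beta_\infty$.

\emph{Global existence.} Let $\eta>0$ be small in terms of this $K$ and of $a$. Choose $\tau_*$ so large that $\|\NN(x\beta(\tau_*))-\NN(x\beta_\infty)\|_3\le\eta$, uniformly in $\eps$. Put $t_2=\tau_*\eps^{-4}$. By Theorem \ref{T1}, for small $\eps$,
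\[
\|n^\eps(t_2)-n_\infty^\eps\|_3\le2\eta .
\]
By Proposition \ref{Pstab}(b), $n^\eps$ is global and $\|n^\eps(t)-n^\eps_\infty\|_3\le C\eta$ for $t\ge t_2$.

\emph{Small energies.} Let $x\le1$. By Lemma \ref{LIR}, $\cG[n^\eps]\le C$ and $\Gamma[n^\eps]\ge-C$ at all times. By \eqref{close} and the previous paragraph, after a time $t_1$ independent of $\eps$ the solution is as close as we wish to $\NN(\Phi)$, for an admissible $\Phi$. Lemmas \ref{Lcoer} and \ref{LIR} then give $\Gamma[n^\eps]\ge cx$ for $t\ge t_1$. Integrating $\partial_tn=\cG[n]-\Gamma[n]n$, we find
\begin{equation}\label{IR}
n^\eps(t,x,\sigma)\le CF(x,\sigma)+C\min(t,1/x)\qquad(x\le1,\ t\ge0).
\end{equation}
In particular $xn^\eps\le C_1$ for $x\le1$. Proposition \ref{Pstab}(b) now gives \eqref{rate} for $t\ge t_2$. For $t\le t_2$, \eqref{rate} follows from the bound on $\|n^\eps\|_3$.

\emph{The lower bound.} If $F$ is bounded, \eqref{IR} gives $n^\eps\le C(1+t)$ for $x\le1$, while $n_\infty^\eps\ge c/x$ there. Hence $n^\eps_\infty-n^\eps\ge c/(2x)$ for $x\le c'/(1+t)$. Since $v^2\rho\asymp x^4$ near zero, we get $\|n^\eps-n^\eps_\infty\|_0^2\gtrsim(1+t)^{-3}$.
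\end{proof}

Corollary \ref{C1} follows from Theorem \ref{T2} and Proposition \ref{PL}.

\section{Appendix}

\subsection{Resonant triangles.}

We use the fact that a continuous semialgebraic function on a closed semialgebraic set grows at most polynomially \cite[Proposition 2.6.2]{BCR}.

\begin{lemma}\label{Lgeo}
We have $\theta_{12}=\theta_{13}+\theta_{23}<\pi/2$, and
\[
\theta_{13}=\eps x_2\,\chi(\eps x_1,\eps x_2),\qquad\theta_{23}=\eps x_1\,\chi(\eps x_2,\eps x_1).
\]
The function $\chi$ is smooth, positive and bounded on $[0,\infty)^2$, and $\chi(0,0)=\sqrt3$. The functions $1/\chi$ and $\nabla\chi$ grow at most polynomially.
\end{lemma}

\begin{proof}
Put $\xi=\eps x$ and $\hat k=\eps k$, so that $\hat k^2=\frac12(\sqrt{1+4\xi^2}-1)$. The function $\hat k(\xi)=\xi-\xi^3/2+\cdots$ is algebraic, odd and analytic on $\RR$. It is increasing, and strictly concave for $\xi>0$. Hence the $\hat k_i$ are the sides of a nondegenerate triangle. Since $\hat k^2$ is strictly convex, $\hat k_3^2>\hat k_1^2+\hat k_2^2$. This means that $\theta_{12}<\pi/2$.

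By oddness, the four factors in Heron's formula can be written as
\begin{gather*}
\hat k_1+\hat k_2-\hat k_3=\xi_1\xi_2\xi_3\,q_0,\qquad\hat k_1+\hat k_2+\hat k_3=\xi_3q_3,\\
\hat k_3+\hat k_1-\hat k_2=\xi_1q_1,\qquad\hat k_3+\hat k_2-\hat k_1=\xi_2q_2 ,
\end{gather*}
with $q_0,\dots,q_3$ analytic in $(\xi_1,\xi_2)$. They are positive on the closed quadrant. For example, $q_0(0,\xi)=(1-\hat k'(\xi))/\xi^2$. At the origin, $q_0=\frac32$ and $q_1=q_2=q_3=2$. Thus
\[
\frac{\sin\theta_{13}}{\xi_2}=\frac{\xi_1\xi_3}{2\hat k_1\hat k_3}\sqrt{q_0q_1q_2q_3}
\]
is smooth, positive and semialgebraic, and it equals $\sqrt3$ at the origin.

The function $\cos\theta_{13}$ is also semialgebraic. It is positive on the closed quadrant, since it equals $\hat k'(\xi_2)$ at $\xi_1=0$. This gives the smoothness of $\chi$ and the growth bounds. Finally $\sin\theta_{13}\le\hat k_2/\hat k_3\lesssim\xi_2$ for $\xi_3\ge1$, so $\chi$ is bounded.
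\end{proof}

\subsection{The Bogoliubov amplitude.}\label{SM}

Let $u_i,v_i$ be the Bogoliubov coefficients. They satisfy $u_i^2-v_i^2=1$ and $(u_i-v_i)^2=S_i:=\hat k_i(1+\hat k_i^2)^{-1/2}$. Up to a constant, the amplitude of the process $3\to1+2$ is (see \cite{IG})
\[
(u_1-v_1)(u_2u_3+v_2v_3)+(u_2-v_2)(u_1u_3+v_1v_3)-(u_3-v_3)(u_1v_2+v_1u_2).
\]
This equals $\frac12\sqrt{S_1S_2S_3}\,(3+q)$, where $q=(S_1+S_2-S_3)/(S_1S_2S_3)$. Hence
\[
\mm=\Big(\frac{3+q}6\Big)^2\prod_{i=1}^3(1+\hat k_i^2)^{-1/2}.
\]
The function $S(\xi)=2\xi/(1+\sqrt{1+4\xi^2})=\xi-\xi^3+\cdots$ is odd, analytic and increasing, and it is concave for $\xi>0$. As above, $q$ is smooth and semialgebraic on the closed quadrant, with $q\ge0$ and $q(0,0)=3$. If $\xi_1\le\xi_2$, then $q\le1/(S_2S_3)$, so $q$ is bounded. Since $1+\hat k^2\asymp1+\xi$, condition (M) holds with $\gamma=\frac12$.

\subsection{Legendre polynomials.}

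\begin{lemma}\label{Lleg}
For $0<\theta\le\theta'\le\pi/2$ and all $\ell$,
\[
|P_\ell(\cos\theta)-P_\ell(\cos\theta')|\le C\Big(\frac{\theta'-\theta}\theta\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\ell\ge1$. The classical bounds for Jacobi polynomials \cite[Theorem 7.32.2]{Sz} give, on $(0,\pi/2]$,
\[
|P_\ell(\cos\theta)|\lesssim(\ell\theta)^{-1/2},\qquad\Big|\frac d{d\theta}P_\ell(\cos\theta)\Big|\lesssim(\ell/\theta)^{1/2}.
\]
So the difference is bounded both by $C(\ell\theta)^{-1/2}$ and by $C(\theta'-\theta)(\ell/\theta)^{1/2}$. Take the geometric mean.
\end{proof}

\begin{lemma}\label{Lang}
Let $I=[l,L]$ with $L\ge5l>0$, and let $\eps\ge0$ be small depending on $I$. Put
\[
D_I(h)=\iint_{x_1,x_2\ge l,\ x_3\le L}\int|\delta h|^2\,dU\,dx_1dx_2 .
\]
Let $\lambda$ be multiplication by $\lambda_\ell=\min(1,\eps^2\ell^2)$ on harmonics of degree $\ell$. Write $h=x\,d(\sigma)+h'$, with $h'(\cdot,\sigma)$ orthogonal to $x$ in $L^2(I)$. Then
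\[
\|\lambda\Pi_{\ge2}d\|_{L^2}^2\le C_ID_I(h),\qquad\|h'\|_I^2\le C_I\big(D_I(h)+\eps^4\|\Pi_{\le1}h\|_I^2\big).
\]
\end{lemma}

\begin{proof}
The form $D_I$ is diagonal in spherical harmonics. So we may take $h=h(x)Y(\sigma)$, with $Y$ normalised and of degree $\ell$. Put $\zeta=(h(x_1),h(x_2),-h(x_3))$ and $(s_1,s_2,s_3)=(\theta_{13},-\theta_{23},0)$. Then
\[
G:=\int|\delta h|^2dU=\sum_{i,i'}\zeta_i\zeta_{i'}P_\ell(\cos(s_i-s_{i'})).
\]
We use the classical formula
\[
P_\ell(\cos\theta)=\sum_{j=0}^\ell\alpha_j\alpha_{\ell-j}e^{\mathrm i(\ell-2j)\theta},\qquad\alpha_j=4^{-j}\binom{2j}j\gtrsim(1+j)^{-1/2}.
\]
It gives
\[
G\gtrsim\frac1{\ell+1}\sum_{j=0}^\ell|T_j|^2,\qquad T_j=\sum_i\zeta_ie^{\mathrm i(\ell-2j)s_i}.
\]

Let $\ell\ge2$ and $\eps>0$. On our set of triads the differences $|s_i-s_{i'}|$, $i\ne i'$, are comparable to $\eps$. Choose an integer $q$ with $1\le q\le\max(1,\ell/4)$, $2q\theta_{12}\le\pi$ and $q\eps\asymp\min(\eps\ell,1)$. The three numbers $e^{-2\mathrm iqs_i}$ are then separated by at least $cq\eps$. Solving a Vandermonde system gives
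\[
(q\eps)^4|\zeta|^2\lesssim|T_j|^2+|T_{j+q}|^2+|T_{j+2q}|^2 .
\]
Summing over $0\le j\le\ell-2q$, we obtain
\begin{equation}\label{gram}
\lambda_\ell^2|\zeta|^2\lesssim G\qquad(\ell\ge2).
\end{equation}
This is trivial for $\eps=0$. Every $x\in I$ belongs to a family of triads of length at least $l$, as $x_1$ if $x\le L-2l$ and as $x_3$ if $x\ge3l$. So \eqref{gram} integrates to $\lambda_\ell^2\|h\|^2_{L^2(I)}\lesssim D_I(h)$. This proves the first claim.

Next, $G$ is a non negative quadratic form with unit diagonal. Hence $|\sum_i\zeta_iP_\ell(\cos s_i)|\le G^{1/2}$. Also $|1-P_\ell(\cos s_i)|\lesssim\lambda_\ell$. Therefore
\[
|\zeta_1+\zeta_2+\zeta_3|^2\lesssim G+\lambda_\ell^2|\zeta|^2 .
\]
The last term is $O(G)$ if $\ell\ge2$, and $O(\eps^4|\zeta|^2)$ if $\ell\le1$. It remains to prove that
\[
\|h'\|_{L^2(I)}^2\lesssim\iint_{x_1,x_2\ge l,\ x_3\le L}|h(x_1)+h(x_2)-h(x_1+x_2)|^2dx_1dx_2 .
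\]
The form on the right is multiplication by a function bounded below, plus a Hilbert--Schmidt form. It is therefore coercive on the orthogonal complement of its kernel. If $h$ is in the kernel, differentiation in the sense of distributions shows that $\partial_xh$ is constant on $(l,L-l)$ and on $(2l,L)$. These intervals overlap, so $h$ is affine, and the equation makes it linear.
\end{proof}

\end{document}
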